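\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\RR}{\operatorname{RR}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\Prim}{\operatorname{Prim}}

\keywords{Real rank; Stable rank; Nuclear dimension; Almost commuting matrices}
\subjclass[2020]{Primary 46L05, Secondary 46L85, 46L55}

\begin{document}

\title[Real rank and nuclear dimension]{In finite nuclear dimension, higher real rank comes from finite-dimensional representations}
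\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the real rank of every $C^*$-algebra of finite nuclear dimension, up to the distinction between zero and one, from its finite-dimensional irreducible representations. In particular, the real rank never exceeds the nuclear dimension, and it is at most one if the nuclear dimension is finite and there are no such representations. A parallel formula gives the stable rank of separable $C^*$-algebras of finite decomposition rank. We apply these results to extensions, tensor products and crossed products.
\end{abstract}

\maketitle

\section*{Introduction}

Covering dimension has been carried over to $C^*$-algebras in two ways. The stable rank of Rieffel \cite{Ri} and the real rank of Brown and Pedersen \cite{BP} ask whether tuples can be perturbed to unimodular ones. The decomposition rank \cite{KW} and the nuclear dimension \cite{WZ2} count the colours needed in completely positive approximations, and they are central to the classification programme. When Winter introduced the completely positive rank, the forerunner of these last two invariants, he asked how it is related to the real and stable ranks, and he noted that it dominated the real rank in all of his examples \cite[5.1.5]{W1}.

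Precise answers are known at two opposite ends. Beggs and Evans \cite{BE} showed that $C(X,M_n)$ has real rank $\lceil \dim X/(2n-1)\rceil$, and Brown \cite{Br} extended this formula to CCR algebras of finite topological dimension. On the other hand, a simple separable unital $C^*$-algebra of finite nuclear dimension is a matrix algebra or is $\mathcal Z$-stable \cite{W2}, so its real rank is at most one by \cite{Ror2}. Between these cases, the main difficulty is that real rank is hard to control under extensions; see \cite{Br,Th}. The $\mathcal Z$-stability theorem has recently been extended to separable algebras with no elementary subquotients \cite{OA}. In general, however, elementary, stably finite and purely infinite subquotients can all be interlaced.

In this paper, we settle the comparison problem for nuclear dimension and decomposition rank. Let $d_n(A)$ be the dimension of the space of $n$-dimensional irreducible representations of $A$. We prove that
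$$
 \max\{1,\RR(A)\}=\sup_{n\geq1}\ \max\Bigl\{1,\Bigl\lceil\frac{d_n(A)}{2n-1}\Bigr\rceil\Bigr\}
$$
for every $C^*$-algebra $A$ of finite nuclear dimension, and we prove the corresponding formula for the stable rank when $A$ is separable and has finite decomposition rank. Thus Brown's formulas hold with no type~I assumption. We also obtain $\RR(A)\leq\dn(A)$ for all $C^*$-algebras.

The method comes from the proof by An and Liu \cite{AL} that complexity rank one implies real rank zero. They apply Lin's theorem on almost commuting matrices inside a finite-dimensional piece of the decomposition, so that the cutting element commutes exactly with a localized self-adjoint element, and then they estimate in three spectral corners. We apply Lin's theorem inside each colour of a completely positive approximation, where the image of the unit plays the part of the cutting element. A three-corner estimate then shows that the perturbations made in different colours cannot cancel. The outcome is an analogue of the von Neumann--Wigner non-crossing rule: a generic self-adjoint element has kernel of dimension at most $\dn(A)$ in \emph{every} irreducible representation. A second element can then be made injective on these kernels.

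Section 1 collects definitions and quoted results. In Section 2 we derive a factorization from Lin's theorem, and Section 3 contains the kernel estimates. The main theorems and their applications are in Section 4.

\section{Preliminaries}

\begin{definition}[\cite{BP,Ri}]
A tuple $(x_1,\dots,x_m)$ in a unital $C^*$-algebra $A$ is \emph{unimodular} if $\sum_i x_i^*x_i$ is invertible. We have $\RR(A)\leq m$ if the unimodular tuples are dense in $(A_{sa})^{m+1}$, and $\sr(A)\leq m$ if they are dense in $A^m$. The ranks of a non-unital algebra are those of its unitization.
\end{definition}

A completely positive contractive (c.p.c.) map has \emph{order zero} if it preserves orthogonality of positive elements. By \cite{WZ1}, such a map $\Phi\colon B\to\mathcal B(H)$, with $B$ unital, has the form $\Phi(b)=h\rho(b)$. Here $h=\Phi(1)$, and $\rho$ is a $*$-homomorphism that commutes with $h$ and sends $1$ to the support projection of $h$. In particular, $\Phi(b)\Phi(b')=h\Phi(bb')$.

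\begin{definition}[\cite{KW,WZ2}]
We have $\dn(A)\leq d$ if there are nets of finite-dimensional algebras $F=F_0\oplus\dots\oplus F_d$, c.p.c.\ maps $\psi\colon A\to F$ and maps $\varphi\colon F\to A$ that are c.p.c.\ of order zero on each $F_i$, such that $\varphi\psi\to\mathrm{id}_A$ pointwise in norm. If the maps $\varphi$ can also be chosen contractive, then $\dr(A)\leq d$.
\end{definition}

Neither invariant increases on passing to ideals, quotients or unitizations. Every countable subset of $A$ lies in a separable subalgebra of nuclear dimension at most $\dn(A)$ \cite[Proposition 2.6]{WZ2}.

\begin{definition}
Let $\Prim_n(A)$ be the locally compact Hausdorff space of kernels of $n$-dimensional irreducible representations of $A$. Let $d_n(A)$ be the supremum of the covering dimensions of its compact subsets, with $d_n(A)=0$ if it is empty. Let $J_n(A)$ be the intersection of the kernels of all irreducible representations of dimension at most $n$, and put $A^{[n]}=A/J_n(A)$.
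\end{definition}

The numbers $d_n(A)$ do not change when a unit is adjoined. For separable $A$ we have $d_n(A)\leq\dn(A)$, by \cite[Corollary 2.10]{WZ2} applied to the $n$-homogeneous subquotient.

\begin{theorem}[{\cite[Theorem 3.9]{Br}}]\label{thm:brown}
For every $C^*$-algebra $A$ and every $N\geq1$,
$$
 \RR(A^{[N]})=\max_{n\leq N}\Bigl\lceil\frac{d_n(A)}{2n-1}\Bigr\rceil,\qquad
 \sr(A^{[N]})=\max_{n\leq N}\Bigl\lceil\frac{2n-1+d_n(A)}{2n}\Bigr\rceil .
$$
\end{theorem}

\begin{theorem}[\cite{Lin,FR}]\label{thm:lin}
For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $x,y$ are self-adjoint contractions in a finite-dimensional $C^*$-algebra and $\norm{xy-yx}<\delta$, then $x,y$ are within $\varepsilon$ of commuting self-adjoint elements of that algebra.
\end{theorem}

We write $\precsim$ for Cuntz subequivalence. For a lower semicontinuous trace $\tau\colon A_+\to[0,\infty]$, put $d_\tau(a)=\lim_n\tau(a^{1/n})$. The next statement is \cite[Theorem 1 and Lemma 1]{Rob}, combined with the fact that lower semicontinuous $2$-quasitraces on exact $C^*$-algebras are traces \cite[Remark 2.29]{BK}.

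\begin{theorem}\label{thm:robert}
Let $\dn(A)\leq d$ and $a,r_0,\dots,r_d\in A_+$. If $d_\tau(a)\leq\frac12d_\tau(r_i)$ for all $i$ and all lower semicontinuous traces $\tau$, then $a\precsim r_0\oplus\dots\oplus r_d$.
\end{theorem}

We index the matrix units of $M_{n+1}$ as $e_{jl}$, $0\leq j,l\leq n$. Part (i) below is a form of Glimm's lemma.

\begin{lemma}\label{lem:glimm}
{\rm (i)} If $\sigma$ is an irreducible representation of $A$ and $\xi_0,\dots,\xi_n$ are orthonormal vectors, there is a c.p.c.\ order zero map $\kappa\colon M_{n+1}\to A$ with $\sigma(\kappa(e_{jl}))\xi_l=\xi_j$ for all $j,l$.

{\rm (ii)} $J_n(A)$ is the closed ideal generated by the ranges of all c.p.c.\ order zero maps $M_{n+1}\to A$.
\end{lemma}

\begin{proof}
By Kadison's transitivity theorem, the elements of $A$ that are reduced by $\operatorname{span}\{\xi_j\}$ form a $C^*$-algebra that maps onto $M_{n+1}$. The cone over $M_{n+1}$ is projective \cite{Lo}, so this surjection has an order zero section. This proves (i). By (i), the ideal described in (ii) is killed by no irreducible representation of dimension greater than $n$. It is killed by all the others, since there is no nonzero order zero map $M_{n+1}\to M_k$ for $k\leq n$.
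\end{proof}

\section{A factorization from Lin's theorem}

\begin{definition}
A unital $C^*$-algebra $B$ \emph{has signs} if for each $x\in B_{sa}$ there is a self-adjoint unitary $s\in B$ with $sx=|x|$. We call $s$ a \emph{sign} of $x$. Taking adjoints shows that $s$ commutes with $x$. The zero algebra is allowed.
\end{definition}

\begin{lemma}\label{lem:signs}
Suppose that $B$ has signs, and let $x\in B_{sa}$.

{\rm (i)} All quotients and corners of $B$ have signs.

{\rm (ii)} For $r\in\mathbb R$, there is a projection $p$ commuting with $x$ such that $xp\leq rp$ and $x(1-p)\geq r(1-p)$.

{\rm (iii)} For $L>0$, there is a projection $q$ commuting with $x$ such that $\norm{xq}\leq L$ and $x^2(1-q)\geq L^2(1-q)$.
\end{lemma}

\begin{proof}
(i) For quotients, lift the given element. Let $y$ be self-adjoint in a corner $eBe$, and let $s$ be a sign of $y'=y+(\norm y+1)(1-e)$. Since $e\in C^*(1,y')$, the element $s$ commutes with $e$, and $se$ is a sign of $y$ in $eBe$.

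(ii) Take $p=(1-s)/2$, where $s$ is a sign of $x-r$.

(iii) Apply (ii) to $x$ and $L$ to get $p$. Then apply (ii) to $-xp$ and $L$ in $pBp$ to get $q\leq p$.
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$, and regard $A$ as a subalgebra of its ultrapower $A_\omega$. The point of the next proposition is that the first maps are multiplicative and the middle algebras still have signs.

\begin{proposition}\label{prop:factor}
Let $A$ be separable and unital, with $\dn(A)\leq d$. There are unital $C^*$-algebras $B_0,\dots,B_d$ with signs, unital $*$-homomorphisms $\pi_i\colon A\to B_i$ and c.p.c.\ order zero maps $\Phi_i\colon B_i\to A_\omega$ such that
\begin{equation}\label{eq:factor}
 a=\sum_{i=0}^d\Phi_i(\pi_i(a))\qquad(a\in A).
\end{equation}
If $\dr(A)\leq d$, we can also arrange that every $b\in B_i$ has the form $u|b|$ with $u\in B_i$ unitary.
\end{proposition}

\begin{proof}
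By \cite[Proposition 3.2]{WZ2} (see also \cite[Proposition 1]{Rob}), there are ultraproducts $F_0,\dots,F_d$ of finite-dimensional $C^*$-algebras and c.p.c.\ order zero maps $\psi_i\colon A\to F_i$ and $\varphi_i\colon F_i\to A_\omega$ with $\sum_i\varphi_i\psi_i(a)=a$. Fix $i$ and drop it from the notation. Put
$$
 k=\psi(1),\qquad D=F\cap\{k\}',\qquad J=\{b\in D: kb=0\},\qquad B=D/J.
$$

Let $x\in D_{sa}$. By Theorem \ref{thm:lin}, $x$ and $k$ have bounded self-adjoint representatives $(x_n)$ and $(k_n)$ with $x_nk_n=k_nx_n$ for every $n$. Put $s_n=2\chi_{[0,\infty)}(x_n)-1$. Each $s_n$ commutes with $k_n$, so $(s_n)$ represents a sign of $x$ that lies in $D$. Thus $D$ has signs, and so does $B$.

Next we define $\pi$, in the manner of the supporting maps of \cite[Section 1]{BBSTWW}. For $a\in A$, the elements $b_m=(k+1/m)^{-1}\psi(a)$ lie in $D$ and satisfy $\norm{b_m}\leq\norm a$ and $\norm{kb_m-\psi(a)}\leq\norm a/m$. A diagonal argument in the ultraproduct gives $b\in D$ with $kb=\psi(a)$. This $b$ is unique modulo $J$, and we set $\pi(a)=b+J$. The map $\pi$ is linear, unital and $*$-preserving. If $b,b',b''$ correspond to $a,a',aa'$, then
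$$
 k^2bb'=\psi(a)\psi(a')=k\psi(aa')=k^2b''.
$$
Hence $bb'-b''\in J$, and $\pi$ is multiplicative.

Define $\Phi(b+J)=\varphi(kb)$. This map is c.p.c. If $b,b'\in D_+$ and $bb'\in J$, then $kb$ and $kb'$ are orthogonal positive elements, so $\Phi$ has order zero. Since $\Phi\pi=\varphi\psi$, we obtain \eqref{eq:factor}.

If $\dr(A)\leq d$, the maps $\psi_i$ can be chosen multiplicative \cite[Proposition 5.1]{KW}. Then $k$ is a projection and $B\cong kFk$. This corner is again an ultraproduct of finite-dimensional algebras, so it has unitary polar decompositions.
\end{proof}

\begin{lemma}\label{lem:module}
In Proposition \ref{prop:factor}, put $h_i=\Phi_i(1)$, so that $\sum_ih_i=1$.

{\rm (i)} We have $a\Phi_i(b)a'=\Phi_i(\pi_i(a)b\pi_i(a'))$ for $a,a'\in A$ and $b\in B_i$.

{\rm (ii)} Let $A_\omega$ act unitally on a Hilbert space $H$, let $\lambda>0$, and let $P$ be the spectral projection of $h_i$ for $[\lambda,1]$. Then $P$ commutes with $A$, and there is a unital representation $\rho$ of $B_i$ on $PH$, commuting with $h_i$, such that
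$$
 P\Phi_i(b)=h_i\rho(b)P,\qquad Pa=\rho(\pi_i(a))P\qquad(a\in A,\ b\in B_i).
$$
\end{lemma}

\begin{proof}
In any unital representation of $A_\omega$, write $\Phi_i=h_i\rho_i$ as in Section 1. For $a\in A_{sa}$, put $a_i=\rho_i(\pi_i(a))$. Applying \eqref{eq:factor} to $1$, $a$ and $a^2$ gives
$$
 \sum_i(a_i-a)h_i(a_i-a)=a^2-a^2-a^2+a^2=0.
$$
The summands are positive, so $h_ia=h_ia_i$. This element is self-adjoint, so $h_i$ commutes with $a$. Part (i) follows by taking a faithful representation. For (ii), restrict $\rho_i$ to $PH$, where $h_i$ is invertible.
\end{proof}

\section{The kernel estimates}

We first construct a perturbation that is almost supported under a given positive element $f$ and that opens a gap on vectors concentrated under $f$. The error is split into two parts, because the other colours will contribute errors of two kinds.

\begin{lemma}\label{lem:corner}
Suppose that $B$ has signs. Let $x\in B_{sa}$, let $f\in B$ be a positive contraction, and let $L\geq1$ and $0<\theta<1$. There is a self-adjoint contraction $t\in B$ with
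\begin{equation}\label{eq:t}
 \norm{xt}\leq L,\qquad \norm{(1-f)t}\leq\theta,
\end{equation}
which has the following property. Let $B$ act unitally on $H$, and let $h\in\mathcal B(H)$ commute with $B$ and satisfy $0<\lambda\leq h\leq1$ for a scalar $\lambda$. If $\xi,\alpha,\beta\in H$ and $(x+ht)\xi=\alpha+\beta$, then
\begin{equation}\label{eq:corner}
 \lambda\norm\xi\leq\norm\beta+\frac4\theta\norm\alpha+\frac{3L}\theta\norm{(1-f)\xi}+\frac3{L\theta}\norm{x\beta}.
\end{equation}
\end{lemma}

\begin{proof}
Take $q$ as in Lemma \ref{lem:signs}(iii), and put $z=q(1-f)^2q$. Lemma \ref{lem:signs}(ii), applied in $qBq$, gives a projection $p\leq q$ commuting with $z$ such that $zp\leq\theta^2p$ and $z(q-p)\geq\theta^2(q-p)$. Let $t$ be a sign of $pxp$ in $pBp$. Then $\norm{xt}\leq\norm{xq}\leq L$ and $\norm{(1-f)t}^2\leq\norm{pzp}\leq\theta^2$.

We estimate $\xi$ in the three corners of $1=(1-q)+(q-p)+p$. Since $(1-q)t=0$, we have $x(1-q)\xi=(1-q)(\alpha+\beta)$. Also $\norm{(1-q)\beta}\leq\norm{x\beta}/L$. Hence
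\begin{equation}\label{eq:outer}
 \norm{(1-q)\xi}\leq\frac{\norm\alpha}L+\frac{\norm{x\beta}}{L^2}.
\end{equation}
In the middle corner, $z\geq\theta^2(q-p)$ gives
\begin{equation}\label{eq:middle}
 \theta\norm{(q-p)\xi}\leq\norm{(1-f)q\xi}\leq\norm{(1-f)\xi}+\norm{(1-q)\xi}.
\end{equation}
In the last corner, $px(1-q)=0$, so
$$
 p(\alpha+\beta)=(pxp+ht)p\xi+px(q-p)\xi .
$$
On $pH$ we have $pxp+ht=t(|pxp|+h)$, which is bounded below by $\lambda$. Therefore
\begin{equation}\label{eq:inner}
 \lambda\norm{p\xi}\leq\norm\alpha+\norm\beta+L\norm{(q-p)\xi}.
\end{equation}
By \eqref{eq:middle} and \eqref{eq:inner},
\begin{align*}
 \lambda\norm\xi&\leq\norm\alpha+\norm\beta+(L+1)\norm{(q-p)\xi}+\norm{(1-q)\xi}\\
 &\leq\norm\alpha+\norm\beta+\frac{3L}\theta\bigl(\norm{(1-f)\xi}+\norm{(1-q)\xi}\bigr).
\end{align*}
Inserting \eqref{eq:outer} gives \eqref{eq:corner}.
\end{proof}

For the rest of this section, $A$ is separable and unital, all representations are unital, and we treat two cases together:
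\begin{itemize}
\item[(R)] $\dn(A)\leq d$ and $V=A_{sa}$;
\item[(S)] $\dr(A)\leq d$ and $V=A$.
\end{itemize}
A property holds for \emph{generic} elements of $V$ if it holds outside a countable union of nowhere dense sets. By Baire's theorem, it then holds on a dense set.

\begin{proposition}\label{prop:thin}
A generic $z\in V$ satisfies $\dim\ker\sigma(z)\leq d$ for every irreducible representation $\sigma$ of $A$.
\end{proposition}

\begin{proof}
Put $\lambda=1/(2d+2)$, choose $\mu>0$ with $(13d+4)\mu<\lambda^{3/2}$, and set
$$
 \theta_j=\mu^{j+1},\qquad L_j=\mu^{-j(d+2)}\quad(0\leq j\leq d),\qquad \gamma=\mu\theta_d/L_d.
$$
For each $i$ we then have
\begin{equation}\label{eq:constants}
 \theta_j\leq\mu\theta_i\ \ (j>i),\qquad L_j\leq\mu L_i\theta_i\ \ (j<i),\qquad \gamma\leq\mu\theta_i/L_i .
\end{equation}
Fix a c.p.c.\ order zero map $\kappa\colon M_{d+1}\to A$. A \emph{$\kappa$-frame} in a representation is a family of unit vectors $\xi_0,\dots,\xi_d$ such that
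$$
 \norm{\kappa(e_{jl})\xi_l-\xi_j}\leq\gamma\qquad(0\leq j,l\leq d).
$$

\smallskip
\noindent\emph{Claim.} For each $z\in V$ there is a contraction $r\in A_\omega$, self-adjoint in case (R), such that no representation of $A_\omega$ has a $\kappa$-frame in the kernel of $z+r$.
\smallskip

Take $B_j,\pi_j,\Phi_j$ from Proposition \ref{prop:factor}. Write $\pi_j(z)=u_jx_j$ with $u_j$ unitary and $x_j$ self-adjoint, taking $u_j=1$ in case (R). Put $f_j=\kappa(e_{jj})$. Let $t_j\in B_j$ be given by Lemma \ref{lem:corner} for $x_j$, $\pi_j(f_j)$, $L_j$ and $\theta_j$, and set
$$
 r_j=\Phi_j(u_jt_j),\qquad r=r_0+\dots+r_d.
$$
The map $\sum_j\Phi_j\colon\bigoplus_jB_j\to A_\omega$ is unital and completely positive, so $\norm r\leq1$. For $i\neq j$ we have $f_i=(1-f_j)f_i$. Thus Lemma \ref{lem:module}(i) and \eqref{eq:t} give
\begin{equation}\label{eq:rj}
 \norm{r_jf_i}\leq\theta_j\quad(i\neq j),\qquad \norm{z^*r_j}=\norm{\Phi_j(x_jt_j)}\leq L_j.
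\end{equation}

Suppose that $(\xi_j)$ is a $\kappa$-frame in the kernel of $z+r$. Choose $i$ with $\langle h_i\xi_0,\xi_0\rangle\geq2\lambda$, and take $P$ and $\rho$ from Lemma \ref{lem:module}(ii). We let $B_i$ act on $PH$ through $\rho$. Since $h_i\leq\lambda+P$, we have $\norm{P\xi_0}^2\geq\lambda$. Put $\xi=P\xi_i$. As $P$ commutes with $A$,
\begin{equation}\label{eq:xi}
 \norm\xi\geq\norm{P\kappa(e_{0i})\xi_i}\geq\lambda^{1/2}-\gamma,\qquad \norm{(1-\pi_i(f_i))\xi}\leq\gamma.
\end{equation}
Applying $u_i^*P$ to the equation $(z+r)\xi_i=0$, we get $(x_i+h_it_i)\xi=\alpha+\beta$, where
$$
 \alpha=-u_i^*P\sum_{j>i}r_j\xi_i,\qquad \beta=-u_i^*P\sum_{j<i}r_j\xi_i.
$$
By \eqref{eq:rj}, $\norm{r_j\xi_i}\leq\theta_j+\gamma$ for $j\neq i$. Moreover, $x_iu_i^*P=Pz^*$. Hence \eqref{eq:constants} and \eqref{eq:rj} imply
$$
 \norm\alpha\leq2d\mu\theta_i,\qquad \norm\beta\leq2d\mu,\qquad \norm{x_i\beta}\leq d\mu L_i\theta_i.
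$$
Now \eqref{eq:corner} and \eqref{eq:xi} yield
$$
 \lambda^{3/2}-\mu\leq\lambda\norm\xi\leq2d\mu+8d\mu+3\mu+3d\mu=(13d+3)\mu.
$$
This contradicts the choice of $\mu$ and proves the Claim.

Let $Z_\kappa$ be the set of $z\in V$ whose kernel contains a $\kappa$-frame in some representation of $A$. We show that $Z_\kappa$ is nowhere dense. Given $z\in V$ and $\varepsilon>0$, apply the Claim to $z/\varepsilon$, and represent $r$ by contractions $v_n\in V$. Suppose that for every $n$ some representation of $A$ had a $\kappa$-frame with $\norm{(z+\varepsilon v_n)\xi_j}<1/n$ for all $j$. The ultraproduct of these representations would contradict the Claim. So for some $n$ there is no such frame, and the open ball of radius $1/n$ about $z+\varepsilon v_n$ misses $Z_\kappa$.

Finally, let $\kappa$ range over a countable norm-dense set of c.p.c.\ order zero maps $M_{d+1}\to A$. By Lemma \ref{lem:glimm}(i), any $d+1$ orthonormal vectors in an irreducible representation form a $\kappa$-frame for one of these maps. Thus every $z\notin\bigcup_\kappa Z_\kappa$ has the stated property.
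\end{proof}

We now separate such kernels from the kernel of a second element, by sending them into a part of the algebra that this element almost misses. Brown uses a perturbation of a similar kind in the proof of \cite[Theorem 3.12]{Br}. Put
$$
 N=(d+1)(2d+6).
$$

\begin{lemma}\label{lem:separate}
Suppose that $x\in A$ satisfies $\dim\ker\sigma(x)\leq d$ for every irreducible representation $\sigma$. Let $\kappa\colon M_{N+1}\to A$ be c.p.c.\ of order zero, and let $y\in A$ and $\varepsilon>0$. Then there is a contraction $w\in A$ such that $y'=y+\varepsilon(w+w^*)$ satisfies $\norm{y'\xi}\geq\varepsilon/8$ for every unit vector $\xi$, in any representation, with
$$
 x\xi=0\qquad\text{and}\qquad\langle\kappa(e_{00})\xi,\xi\rangle\geq3/4.
$$
\end{lemma}

\begin{proof}
Let $\hat\kappa\colon C_0(0,1]\otimes M_{N+1}\to A$ be the $*$-homomorphism with $\hat\kappa(\mathrm{id}\otimes e)=\kappa(e)$, and write $g_{jl}=\hat\kappa(g\otimes e_{jl})$ for $g\in C_0(0,1]$. Put $a(s)=(s-1/4)_+$, and choose $b,c\in C_0(0,1]$ with values in $[0,1]$ such that $ab=a$ and $bc=b$. Partition $\{1,\dots,N\}$ into $d+1$ blocks, each of size $2d+6$.

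Put $\eta=\varepsilon/(8d+8)$. For $\delta>0$ and each block $I$, define
\begin{gather*}
 p_\delta=\delta(\delta+x^*x)^{-1},\qquad c_I=\sum_{j\in I}c_{jj},\qquad T_{I,\delta}=c_Iyp_\delta y^*c_I,\\
 S_{I,\delta}=T_{I,\delta}(\eta^2+T_{I,\delta})^{-1},\qquad E_{I,\delta}=\sum_{j\in I}c_{0j}S_{I,\delta}c_{j0}.
\end{gather*}
The function $s\mapsto s/(\eta^2+s)$ is operator monotone, so $S_{I,\delta}$ and $E_{I,\delta}$ decrease as $\delta\downarrow0$.

We first show that
\begin{equation}\label{eq:dini}
 \norm{E_{I,\delta}}\leq d+1\qquad\text{for all small }\delta.
\end{equation}
In an irreducible representation, $p_\delta$ converges strongly to the projection onto $\ker x$. So $S_{I,\delta}$ converges strongly to a positive contraction $S$ of rank at most $d$. For a unit vector $\zeta$, the vectors $c_{j0}\zeta$ are pairwise orthogonal and have norm at most one, whence
$$
 \lim_{\delta\downarrow0}\langle E_{I,\delta}\zeta,\zeta\rangle=\sum_{j\in I}\langle Sc_{j0}\zeta,c_{j0}\zeta\rangle\leq\operatorname{Tr}(S)\leq d.
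$$
The function $\nu\mapsto\lim_{\delta\downarrow0}\nu(E_{I,\delta})$ on the state space of $A$ is affine and upper semicontinuous, and it is at most $d$ on pure states. By Bauer's maximum principle, it is at most $d$ everywhere. The decreasing compact sets $\{\nu:\nu(E_{I,\delta})\geq d+1\}$ therefore have empty intersection, which proves \eqref{eq:dini}.

Fix $\delta$ such that \eqref{eq:dini} holds for all blocks, and drop it from $T$, $S$ and $E$. Put
$$
 Y_I=c_I(1-S_I)c_I,\qquad R_I=(Y_I-1/2)_+ .
$$
The $R_I$ are positive contractions, orthogonal to each other and to $\kappa(e_{00})$. Since $(1-S_I)T_I(1-S_I)\leq\eta^2/4$, we have $\norm{Y_Iyp_\delta^{1/2}}\leq\eta/2$. The support projection $q_I\in A^{**}$ of $R_I$ satisfies $q_I\leq4Y_I^2$, so
\begin{equation}\label{eq:room}
 \norm{q_Iyp_\delta^{1/2}}\leq\eta.
\end{equation}

For $j\in I$ we have $c_Ib_{j0}=b_{j0}=c_{j0}b_{00}$. Using $R_I\geq Y_I-1/2$ and \eqref{eq:dini}, we obtain
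$$
 \sum_{j\in I}b_{0j}R_Ib_{j0}\geq\sum_{j\in I}b_{0j}\bigl(\tfrac12-S_I\bigr)b_{j0}
 =(d+3)b_{00}^2-b_{00}E_Ib_{00}\geq2b_{00}^2.
$$
Note that $\sum_{j\in I}b_{j0}b_{0j}\leq1$ and $a^{1/n}\leq b^2$ for all $n$. Hence every lower semicontinuous trace $\tau$ satisfies
$$
 2d_\tau(a_{00})\leq2\tau(b_{00}^2)\leq\sum_{j\in I}\tau\bigl(R_I^{1/2}b_{j0}b_{0j}R_I^{1/2}\bigr)\leq\tau(R_I)\leq d_\tau(R_I).
$$
Theorem \ref{thm:robert} gives $a_{00}\precsim R$, where $R=\sum_IR_I$. By \cite[Proposition 2.4]{Ror1}, there is $w\in A$ with
$$
 w^*w=(a_{00}-1/4)_+=(\kappa(e_{00})-1/2)_+,\qquad ww^*\in\overline{RAR}.
$$
Then $\norm w\leq1$, $w^2=0$ and $w^*=w^*\sum_Iq_I$. By \eqref{eq:room},
$$
 \norm{w^*yp_\delta^{1/2}}\leq(d+1)\eta=\varepsilon/8.
$$
If $\xi$ is as in the statement, then $p_\delta^{1/2}\xi=\xi$ and $\norm{w^*w\xi}\geq1/4$. Therefore
$$
 \norm{y'\xi}\geq\norm{w^*y'\xi}=\norm{w^*yp_\delta^{1/2}\xi+\varepsilon w^*w\xi}\geq\frac\varepsilon4-\frac\varepsilon8=\frac\varepsilon8.\qedhere
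$$
\end{proof}

\begin{proposition}\label{prop:lift}
Let $m\geq2$. Every tuple in $V^m$ whose image in $A^{[N]}$ is unimodular is a limit of unimodular tuples in $V^m$.
\end{proposition}

\begin{proof}
Let $(x_1,\dots,x_m)$ be such a tuple. Unimodularity in $A^{[N]}$ is an open condition. By Proposition \ref{prop:thin}, we may therefore assume that $\dim\ker\sigma(x_1)\leq d$ for all irreducible $\sigma$.

Let $\kappa$ range over a countable norm-dense set of c.p.c.\ order zero maps $M_{N+1}\to A$. Let $W_\kappa$ be the set of $y\in V$ for which some representation has a unit vector $\xi$ with $x_1\xi=y\xi=0$ and $\langle\kappa(e_{00})\xi,\xi\rangle\geq3/4$. Each $W_\kappa$ is nowhere dense, because it misses the open ball of radius $\varepsilon/8$ about the element $y'\in V$ of Lemma \ref{lem:separate}. After another small perturbation, we may assume that $x_2\notin\bigcup_\kappa W_\kappa$.

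If $\sum_ix_i^*x_i$ is not invertible, some pure state vanishes on it. The associated irreducible representation has a unit vector $\xi$ with $x_i\xi=0$ for all $i$. Its dimension is greater than $N$, since the tuple is unimodular in $A^{[N]}$. By Lemma \ref{lem:glimm}(i), $\langle\kappa(e_{00})\xi,\xi\rangle\geq3/4$ for one of our maps $\kappa$. Thus $x_2\in W_\kappa$, a contradiction.
\end{proof}

\section{Main results}

\begin{theorem}\label{thm:main}
Let $A$ be a $C^*$-algebra of finite nuclear dimension, and put
$$
 m=\sup_{n\geq1}\Bigl\lceil\frac{d_n(A)}{2n-1}\Bigr\rceil .
$$
If $m\geq1$, then $\RR(A)=m$. If $m=0$, then $\RR(A)\leq1$.
\end{theorem}

\begin{proof}
We may assume that $A$ is unital. Real rank does not increase in quotients, so $\RR(A)\geq m$ by Theorem \ref{thm:brown}. For the upper bound, we may assume $m<\infty$. Put $d=\dn(A)$, $N=(d+1)(2d+6)$ and $m'=\max\{1,m\}$, and let $x_0,\dots,x_{m'}\in A_{sa}$.

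By Theorem \ref{thm:brown}, $\RR(A^{[N]})\leq m'$. After a small perturbation, we may therefore assume that there is $v\in A$ with
$$
 1-v\sum_ix_i^2\in J_N(A).
$$
By Lemma \ref{lem:glimm}(ii), this element is a limit of finite sums of products $a\kappa(e)a'$, where $a,a'\in A$ and $\kappa\colon M_{N+1}\to A$ is c.p.c.\ of order zero. Only countably many elements and maps are involved. Choose a separable subalgebra $C\subseteq A$ with $\dn(C)\leq d$ that contains these elements, the ranges of these maps, and $1,v,x_0,\dots,x_{m'}$. By Lemma \ref{lem:glimm}(ii) again, $1-v\sum_ix_i^2\in J_N(C)$, so our tuple is unimodular in $C^{[N]}$.

The tuple has length at least two. Case (R) of Proposition \ref{prop:lift} shows that it is a limit of unimodular self-adjoint tuples in $C$. Hence $\RR(A)\leq m'$.
\end{proof}

\begin{theorem}\label{thm:sr}
Let $A$ be a separable $C^*$-algebra of finite decomposition rank, and put
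$$
 m=\sup_{n\geq1}\Bigl\lceil\frac{2n-1+d_n(A)}{2n}\Bigr\rceil .
$$
If $m\geq2$, then $\sr(A)=m$. If $m=1$, then $\sr(A)\leq2$.
\end{theorem}

\begin{proof}
We may assume that $A$ is unital. The inequality $\sr(A)\geq m$ follows from Theorem \ref{thm:brown}. Take $d=\dr(A)$ and $N$ as before. By Theorem \ref{thm:brown}, every tuple of length $\max\{2,m\}$ is a limit of tuples that are unimodular in $A^{[N]}$. Now apply case (S) of Proposition \ref{prop:lift}.
\end{proof}

\begin{remark}
The remaining ambiguity cannot be removed by looking at finite-dimensional representations. A UHF algebra and the Jiang--Su algebra have none, and their real ranks are zero and one. The hypotheses are also needed. Villadsen \cite{V} constructed simple nuclear $C^*$-algebras of real rank greater than one, and $\mathcal O_2$ has finite nuclear dimension \cite{WZ2} but infinite stable rank \cite{Ri}.
\end{remark}

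We can now compare the two kinds of dimension. Part (ii) below extends the upper bound of Beggs and Evans, and $C([0,1]^d,M_k)$ shows that it is sharp.

\begin{corollary}\label{cor:compare}
{\rm (i)} Every $C^*$-algebra satisfies $\RR(A)\leq\dn(A)$.

{\rm (ii)} If $A$ is separable, $\dn(A)\leq d$, and $A$ has no irreducible representation of dimension less than $k$, then $\RR(A)\leq\lceil d/(2k-1)\rceil$.

{\rm (iii)} If $A$ is separable and $\dr(A)\leq d$, then $\sr(A)\leq\max\{2,\lfloor d/2\rfloor+1\}$.
\end{corollary}

\begin{proof}
We prove (i) directly, so as to include the value zero. Let $d=\dn(A)<\infty$ and $a_0,\dots,a_d\in A_{sa}$. We may assume that $A$ is unital and separable. In Proposition \ref{prop:factor}, let $s_i$ be a sign of $\pi_i(a_i)$, and put $a_i'=a_i+\varepsilon\Phi_i(s_i)$. We have $\Phi_i(s_i)^2=h_i^2$, and Lemma \ref{lem:module}(i) gives $a_i\Phi_i(s_i)=\Phi_i(|\pi_i(a_i)|)\geq0$. Hence
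$$
 \sum_i(a_i')^2\geq\varepsilon^2\sum_ih_i^2\geq\frac{\varepsilon^2}{d+1}.
$$
Passing to representing sequences, we find a unimodular self-adjoint tuple in $A$ within $\varepsilon$ of $(a_i)$.

Parts (ii) and (iii) follow from Theorems \ref{thm:main} and \ref{thm:sr} and the inequality $d_n(A)\leq d$, together with (i) when $d=0$.
\end{proof}

Real rank zero is preserved neither by extensions \cite{BP} nor by tensor products \cite{KO}. In finite nuclear dimension, these are the only failures of the expected formulas.

\begin{corollary}
Let $A$ and $B$ have finite nuclear dimension.

{\rm (i)} If $J$ is an ideal of $A$, and $J$ and $A/J$ do not both have real rank zero, then $\RR(A)=\max\{\RR(J),\RR(A/J)\}$.

{\rm (ii)} If $A$ and $B$ are separable, then $\RR(A\otimes B)\leq\max\{1,\RR(A)+\RR(B)\}$.
\end{corollary}

\begin{proof}
(i) Real rank does not increase in ideals or quotients; see \cite[Section 1]{Br}. For the other inequality, each $A^{[n]}$ is an extension of a quotient of $A/J$ by a quotient of $J$. The stated formula holds for CCR algebras \cite[Theorem 3.6]{Br}, so $\RR(A^{[n]})\leq\max\{\RR(J),\RR(A/J)\}$. Apply Theorems \ref{thm:brown} and \ref{thm:main}.

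(ii) The algebra $A\otimes B$ has finite nuclear dimension \cite[Proposition 2.3]{WZ2}. The space $\Prim_n(A\otimes B)$ is the union of the $\sigma$-compact sets $\Prim_k(A)\times\Prim_l(B)$ with $kl=n$. The sum and product theorems for covering dimension, and then Theorem \ref{thm:brown}, give
$$
 d_n(A\otimes B)\leq\max_{kl=n}\bigl(d_k(A)+d_l(B)\bigr)\leq(2n-1)\bigl(\RR(A)+\RR(B)\bigr).
$$
Apply Theorem \ref{thm:main}.
\end{proof}

The next application needs no minimality or freeness.

\begin{corollary}
Let $\alpha$ be a homeomorphism of a finite-dimensional compact metrizable space $X$, and let $X_n$ be the set of points of least period $n$. If $\alpha$ has a periodic point, then
$$
 \RR(C(X)\rtimes_\alpha\mathbb Z)=\max_{X_n\neq\varnothing}\Bigl\lceil\frac{\dim X_n+1}{2n-1}\Bigr\rceil .
$$
Otherwise, the real rank is at most one.
\end{corollary}

\begin{proof}
The crossed product has finite nuclear dimension by the theorem of Hirshberg and Wu \cite{HW}. Its $n$-homogeneous subquotient is $C_0(X_n)\rtimes\mathbb Z$, whose spectrum is $(X_n/\mathbb Z)\times\mathbb T$ \cite[Theorem 8.39]{Wil}. When $X_n$ is nonempty, this space has dimension $\dim X_n+1$. Apply Theorem \ref{thm:main}.
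\end{proof}

\begin{remark}
Corollary \ref{cor:compare}(i) turns every bound on nuclear dimension into a bound on real rank. For example, Guo, Li, Zhang and Zhu \cite{GLZZ} proved that $\dn(C_u^*(X))\leq1$ for bounded geometry spaces $X$ with property A. These uniform Roe algebras therefore have real rank at most one. The value one occurs for $X=\mathbb Z^2$ by \cite[Theorem 3.1]{LW}, while the real rank is zero in asymptotic dimension at most one by \cite{AL}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} Q. An and Z. Liu, \emph{Complexity rank one implies real rank zero}, arXiv:2608.12089.

\bibitem{BE} E. J. Beggs and D. E. Evans, \emph{The real rank of algebras of matrix valued functions}, Internat. J. Math. \textbf{2} (1991), 131--138.

\bibitem{BK} E. Blanchard and E. Kirchberg, \emph{Non-simple purely infinite $C^*$-algebras: the Hausdorff case}, J. Funct. Anal. \textbf{207} (2004), 461--513.

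\bibitem{BBSTWW} J. Bosa, N. P. Brown, Y. Sato, A. Tikuisis, S. White and W. Winter, \emph{Covering dimension of $C^*$-algebras and $2$-coloured classification}, Mem. Amer. Math. Soc. \textbf{257} (2019), no. 1233.

\bibitem{Br} L. G. Brown, \emph{On higher real and stable ranks for CCR $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{368} (2016), 7461--7475. Numbering as in arXiv:0708.3072.

\bibitem{BP} L. G. Brown and G. K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991), 131--149.

\bibitem{FR} P. Friis and M. R{\o}rdam, \emph{Almost commuting self-adjoint matrices---a short proof of Huaxin Lin's theorem}, J. Reine Angew. Math. \textbf{479} (1996), 121--131.

\bibitem{GLZZ} L. Guo, K. Li, J. Zhang and J. Zhu, \emph{Nuclear dimension of uniform Roe algebras}, arXiv:2611.18311.

\bibitem{HW} I. Hirshberg and J. Wu, \emph{The nuclear dimension of $C^*$-algebras associated to homeomorphisms}, Adv. Math. \textbf{304} (2017), 56--89.

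\bibitem{KW} E. Kirchberg and W. Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. \textbf{15} (2004), 63--85.

\bibitem{KO} K. Kodaka and H. Osaka, \emph{Real rank of tensor products of $C^*$-algebras}, Proc. Amer. Math. Soc. \textbf{123} (1995), 2213--2215.

\bibitem{LW} K. Li and R. Willett, \emph{Low-dimensional properties of uniform Roe algebras}, J. Lond. Math. Soc. (2) \textbf{97} (2018), 98--124.

\bibitem{Lin} H. Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. \textbf{13} (1997), 193--233.

\bibitem{Lo} T. A. Loring, \emph{Lifting solutions to perturbing problems in $C^*$-algebras}, Fields Inst. Monogr. 8, Amer. Math. Soc., 1997.

\bibitem{OA} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Ri} M. A. Rieffel, \emph{Dimension and stable rank in the $K$-theory of $C^*$-algebras}, Proc. London Math. Soc. (3) \textbf{46} (1983), 301--333.

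\bibitem{Rob} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. \textbf{4} (2011), 65--71. Numbering as in arXiv:1002.2180.

\bibitem{Ror1} M. R{\o}rdam, \emph{On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992), 255--269.

\bibitem{Ror2} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

\bibitem{Th} H. Thiel, \emph{Real rank of extensions of $C^*$-algebras}, arXiv:2311.03403.

\bibitem{V} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\bibitem{Wil} D. P. Williams, \emph{Crossed products of $C^*$-algebras}, Math. Surveys Monogr. 134, Amer. Math. Soc., 2007.

\bibitem{W1} W. Winter, \emph{Covering dimension for nuclear $C^*$-algebras}, J. Funct. Anal. \textbf{199} (2003), 535--556. Numbering as in arXiv:math/0107218.

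\bibitem{W2} W. Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure $C^*$-algebras}, Invent. Math. \textbf{187} (2012), 259--342.

\bibitem{WZ1} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009), 311--324.

\bibitem{WZ2} W. Winter and J. Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. \textbf{224} (2010), 461--498.

\end{thebibliography}

\end{document}
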